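\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorem*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\To}{\Rightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cat}[1]{\mathbf{#1}}
\newcommand{\Pers}{\operatorname{Pers}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

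\begin{document}

\title{Total persistence at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a function of Sobolev class $W^{k,p}$ on a compact $n$-manifold, where $kp>n$. We prove that the lengths of the finite bars in its sublevelset barcode, in all homological degrees, are summable to the power $n/k$. Every sequence with this summability occurs. The best previous estimate was of weak type, and gave summability only for larger exponents. In particular, Lipschitz functions have bounded degree-$n$ total persistence, and the Betti numbers of the level sets of a $C^n$ function are integrable with respect to the level. The proof supplements polynomial approximation with interleavings in the homotopy category.
\end{abstract}

\maketitle


\section*{Introduction}

The barcode of a function records how the homology of its sublevel sets changes with the level. A rough function can have a great many short bars, while a smooth function ought to have few. To make this precise one forms the \emph{total persistence}, the sum of the $q$-th powers of the lengths of the finite bars, and asks for which exponents~$q$ it is controlled by the regularity of the function.

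On an interval, Banach's indicatrix formula shows that one integrable derivative controls the total length of the bars. Kronrod~\cite{Kronrod}, Vitushkin~\cite{Vitushkin} and Ivanov~\cite{Ivanov} developed versions in several variables, in which one counts the components of the level sets. Yomdin~\cite{Yomdin} obtained bounds for all the Betti numbers of level sets, assuming more derivatives than there are variables.

Within persistence theory there are two lines of work. Cohen-Steiner, Edelsbrunner, Harer and Mileyko~\cite{CEHM} bounded the total persistence of a Lipschitz function on an $n$-manifold for every exponent $q>n$. Polterovich, Polterovich and Stojisavljevi\'c~\cite{PPS}, building on Polterovich and Sodin~\cite{PS}, bounded the total length of the bars on a surface by the $W^{2,2}$ norm, and asked what happens in higher dimensions.

The strongest general result that we know is due to Buhovsky, Payette, Polterovich, Polterovich, Shelukhin and Stojisavljevi\'c~\cite{BPPPSS}. If $kp>n$, then the number $N_\delta(f)$ of bars longer than~$\delta$ satisfies
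\[
N_\delta(f) \leq C\,\delta^{-n/k}\,\norm{f}_{W^{k,p}}^{n/k} + C.
\tag{$*$}
\]
This bounds the total persistence for all $q>n/k$. For $q<n/k$ there is no bound, since there is room for about $r^{-n}$ bumps of width~$r$ and height~$r^k$. At $q=n/k$ the estimate~($*$) leads to a logarithmically divergent sum. Apart from low dimensions and arguments special to connected components, this critical case has to our knowledge remained open. It includes the exponent $q=n$ omitted in~\cite{CEHM}, and the question whether $n$ derivatives control the total length of the bars in dimension~$n$.

In this paper we settle the critical case, under the same hypothesis $kp>n$.

The proof of~($*$) cuts the domain into cubes on which $f$ is within~$\delta$ of a polynomial of degree less than~$k$. One typically needs $\delta^{-n/k}$ cubes, even for a smooth function with no bars to speak of. We therefore need a looser way of saying that $f$ is uncomplicated on a region, and we take it from Bubenik, de~Silva and Scott~\cite{BdSS}. Their observation is that interleavings make sense in any target category and are preserved by every functor. In the homotopy category, a function that is nearly monotone along a tall box is interleaved with its own restriction to one end of the box. So the whole box costs no more than a single cube, however badly the function is approximated there by polynomials. We show that the cubes can be merged into so few boxes that the logarithm disappears.

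\begin{remark*}
Approximation by polynomials on dyadic cubes goes back to Birman and Solomyak~\cite{BS}, and its use in bounding topology to Yomdin. The method for adding up bar counts over a cover comes from~\cite{BPPPSS}. Our stopping rule for cubes is the usual one of Calder\'on and Zygmund. What is new is the collapse of tall boxes, together with the count of these boxes across all scales.
\end{remark*}

\medskip
{\bf Outline.}
Section~\ref{sec:barcodes} fixes notation and states the results.
Section~\ref{sec:counting} uses interleavings to bound the number of long bars in terms of a cover by `simple' boxes.
In Section~\ref{sec:cutting} we construct economical covers of this kind.
Section~\ref{sec:total} contains the main inequality, its sharpness, and its consequences.


\section{Barcodes of Functions}
\label{sec:barcodes}

\subsection{Sublevelset modules}

Let $\cat{R}$ be the poset of real numbers. A continuous function $f$ on a compact polyhedron~$Y$ determines a functor
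\[
\cat{R} \to \cat{Top}, \qquad t \mapsto f^{-1}(-\infty,t].
\]
We compose it with singular homology, over a fixed field and summed over all degrees, to obtain a persistence module $H(f)$. The structure maps for $t<t'$ have finite rank. Such a module is called \emph{q-tame}, and it has a barcode: a multiset of intervals of positive length, well defined except for the inclusion of endpoints~\cite{CdSGO}. We use the following notation.

\begin{itemize}
\item
For $\delta>0$, $N_\delta(V)$ is the number of bars of a module~$V$ that are longer than~$\delta$, infinite bars included. We abbreviate $N_\delta(H(f))$ to $N_\delta(f)$.

\item
For $q>0$, the \emph{degree-$q$ total persistence} is
\[
\Pers_q(f) = \sum_{J} |J|^q,
\]
where $J$ runs over the finite bars of $H(f)$.

\item
$b(Y)$ is the sum of the Betti numbers of~$Y$.
\end{itemize}

The module $H(f)$ has $b(Y)$ infinite bars, and its finite bars have length at most $\max f - \min f$.

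\subsection{The main results}

Throughout, $M$ is a compact smooth Riemannian manifold of dimension $n\geq 1$, possibly with boundary, or else a cube in~$\R^n$. We fix an integer $k \geq 1$ and an exponent $1 \leq p \leq \infty$ with
\[
kp>n,
\]
so that $W^{k,p}(M)$ embeds in the space of continuous functions.

\begin{theorem*}[critical total persistence, \ref{thm:main}]
There is a constant $C=C(M,k,p)$ such that every $f \in W^{k,p}(M)$ satisfies
\[
\Pers_{n/k}(f) \leq C \norm{f}_{W^{k,p}}^{n/k}.
\]
\end{theorem*}

This implies~($*$), by Chebyshev's inequality. It also says everything that can be said about the lengths of the bars.

\begin{theorem*}[bar lengths, \ref{thm:lengths}]
A finite or countable family of positive numbers $(\ell_i)$ is the family of lengths of the finite bars of some $f\in W^{k,p}(M)$ if and only if $\sum_i \ell_i^{n/k}<\infty$.
\end{theorem*}

The cases $k=1$ and $k=n$ are the two questions singled out in the introduction.

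\begin{theorem*}[two special cases, \ref{cor:lipschitz} and~\ref{cor:levels}]
Every Lipschitz function on~$M$ satisfies
\[
\Pers_n(f)\leq C\Lip(f)^n.
\]
If $M$ is closed and $p>1$, then every $f \in C^n(M)$ satisfies
\[
\int_\R b\bigl(f^{-1}(t)\bigr)\,dt \leq C\norm{f}_{W^{n,p}}.
\]
\end{theorem*}

The class $C^n$ is precisely the one in which the Morse--Sard theorem guarantees that almost every level set is a manifold. So no additional smoothness is needed for these manifolds to have integrable topology.


\section{Counting bars with interleavings}
\label{sec:counting}

\subsection{Interleavings}

For $a\geq 0$, let $\Omega_a$ be the translation $t\mapsto t+a$ of~$\cat{R}$. Following~\cite{BdSS}, we say that functors $F,G:\cat{R}\to\cat{D}$ into an arbitrary category are \emph{$(\Omega_a,\Omega_b)$-interleaved} if there are natural transformations
\[
\varphi: F\To G\Omega_a, \qquad \psi: G\To F\Omega_b
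\]
whose two composites are the structure maps $F \To F\Omega_{a+b}$ and $G \To G\Omega_{a+b}$. Applying a functor $\cat{D}\to\cat{E}$ to an interleaving gives an interleaving with the same translations.

\begin{lemma}
\label{lem:stability}
If q-tame modules $V,W$ are $(\Omega_a,\Omega_b)$-interleaved, then $N_{\delta+a+b}(V)\leq N_\delta(W)$ for all $\delta>0$. In particular, if $|f-g|\leq\eps$ everywhere, then $N_{\delta+2\eps}(f)\leq N_\delta(g)$.
\end{lemma}

\begin{proof}
Translating $W$ does not change the lengths of its bars, so we may replace both $a$ and~$b$ by $(a+b)/2$. By the algebraic stability theorem~\cite{CdSGO}, the barcodes are then within bottleneck distance $(a+b)/2$. This gives the first claim. For the second, the inclusions of sublevel sets form an $(\Omega_\eps,\Omega_\eps)$-interleaving in~$\cat{Top}$, and we apply homology.
\end{proof}

\subsection{Gluing}

The results of this subsection are versions of results in~\cite{BPPPSS}. We include proofs for the reader's convenience.

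Call a module \emph{finite} if it is a finite direct sum of interval modules on intervals $[c,d)$, with $c\in\R$ and $d \leq \infty$. Finite modules are closed under kernels, images and cokernels. The number of bars of a finite module is the least number of elements that generate it. This number does not increase when we pass to a finite submodule or quotient~\cite{BL}.

\begin{lemma}
\label{lem:subadditive}
Let $U\subseteq V$ be finite modules. Then $N_\delta(U)$ and $N_\delta(V/U)$ are at most $N_\delta(V)$, and
\[
N_{2\delta}(V)\leq N_\delta(U)+N_\delta(V/U).
\]
\end{lemma}

\begin{proof}
Define a submodule $V^\delta\subseteq V$ by letting $V^\delta(t)$ be the image of $V(t-\delta)\to V(t)$. It has exactly $N_\delta(V)$ bars. The operation $V\mapsto V^\delta$ preserves injections and surjections, which proves the first claim.

Lift $N_\delta(V/U)$ generators of $(V/U)^\delta$ to~$V$, and let $V'$ be the submodule that the lifts generate. Then $V^\delta\subseteq V'+U$, and so $V^{2\delta}\subseteq V'+U^\delta$. The last module is generated by $N_\delta(V/U)+N_\delta(U)$ elements.
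\end{proof}

\begin{proposition}[gluing]
\label{prop:gluing}
Let a compact polyhedron~$Y$ be covered by finitely many compact subpolyhedra~$Y_i$, with no point in more than~$m$ of them. For a nonempty set $\sigma$ of indices, put $Y_\sigma=\bigcap_{i\in\sigma}Y_i$. Then every continuous $f:Y\to\R$ satisfies
\[
N_{2^{m+1}\delta}(f)\leq\sum_\sigma N_\delta(f|_{Y_\sigma}).
\]
\end{proposition}

\begin{proof}
Triangulate $Y$ so that each $Y_i$ is a subcomplex, and so finely that some function $g$, linear on simplices, satisfies $|f-g|\leq\delta/2$. We may compute $H(g)$ and each $H(g|_{Y_\sigma})$ from the full subcomplexes on the vertices where $g\leq t$. Hence these modules are finite.

The Mayer--Vietoris spectral sequence of the cover is natural in~$t$. It shows that $H(g)$ has a filtration with $m$ successive quotients, of which the $a$-th is a subquotient of $\bigoplus_{|\sigma|=a}H(g|_{Y_\sigma})$. Applying Lemma~\ref{lem:subadditive} repeatedly, we get
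\[
N_{2^{m}\delta}(g)\leq\sum_\sigma N_{2\delta}(g|_{Y_\sigma}).
\]
Now use Lemma~\ref{lem:stability} on both sides.
\end{proof}

\subsection{Simple boxes}

A \emph{box} is a product of $n$ compact intervals, some of which may be points. We write points of $\R^n$ as $(x,t)$ with $x\in\R^{n-1}$, and regard the last coordinate as vertical. A \emph{slice} of a box is its intersection with a horizontal hyperplane. From now on, `polynomial' means `real polynomial of degree less than~$k$'.

A function~$f$ is \emph{$\eps$-increasing} on a box~$B$ if
\[
f(x,t)\leq f(x,t')+\eps
\]
whenever $(x,t)$ and $(x,t')$ lie in~$B$ and $t\leq t'$. It is \emph{$\eps$-monotone} on~$B$ if either $f$ or~$-f$ is $\eps$-increasing there.

\begin{lemma}[The Collapse Lemma]
\label{lem:collapse}
Let $f$ be continuous and $\eps$-monotone on a box~$B$. Then there is a slice $B_0$ of~$B$ such that
\[
N_{\delta+\eps}(f|_B)\leq N_\delta(f|_{B_0})
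\qquad\text{for all $\delta>0$.}
\]
\end{lemma}

\begin{proof}
After a vertical reflection if necessary, $f$ is $\eps$-increasing. Let $B_0$ be the bottom slice. Write $F(u)$ and $G(u)$ for the sublevel sets at level~$u$ in $B$ and in~$B_0$.

Moving a point vertically downwards raises the value of~$f$ by at most~$\eps$. Vertical projection therefore gives maps $\varphi:F(u)\to G(u+\eps)$, and inclusion gives maps $\psi:G(u)\to F(u)$. Both families are natural in~$u$. The composite $\varphi\psi$ is the inclusion $G(u)\to G(u+\eps)$. The composite $\psi\varphi$ is homotopic to the inclusion $F(u)\to F(u+\eps)$, by sliding along vertical segments.

So $F$ and $G$ are $(\Omega_\eps,\Omega_0)$-interleaved as functors into the homotopy category. Apply homology and Lemma~\ref{lem:stability}.
\end{proof}

\begin{definition}
A box~$B$ is \emph{$\eps$-simple} for~$f$ if at least one of the following holds.
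\begin{itemize}
\item
On $B$, the function $f$ is uniformly within $\eps$ of a polynomial.
\item
The function $f$ is $\eps$-monotone on~$B$, and on each slice of~$B$ it is uniformly within $\eps$ of a polynomial, which may depend on the slice.
\end{itemize}
\end{definition}

Any box contained in an $\eps$-simple box is again $\eps$-simple.

\begin{corollary}
\label{cor:simple}
There is a constant $C_0=C_0(n,k)$ such that $N_{4\eps}(f|_B)\leq C_0$ whenever $\eps>0$, $f$ is continuous, and $B$ is $\eps$-simple for~$f$.
\end{corollary}

\begin{proof}
The number of bars of a polynomial on a box is bounded by a constant $C_0(n,k)$. This is a standard consequence of Morse theory on the faces of the box and B\'ezout's theorem; see~\cite{BPPPSS}. In the first case of the definition, apply Lemma~\ref{lem:stability}. In the second case, apply the Collapse Lemma and then Lemma~\ref{lem:stability}.
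\end{proof}


\section{Cutting a cube into simple boxes}
\label{sec:cutting}

In this section $p<\infty$, and $f$ is a smooth function on $Q_0=[0,1]^n$ with $\norm{f}_{W^{k,p}}\leq1$. The letter~$C$ stands for constants that depend only on $n,k,p$. We let $\delta$ range over the set
\[
\Delta=\{1,\ 2^{-k},\ 2^{-2k},\ \dots\}.
\]
Our goal is to cover $Q_0$, for each $\delta\in\Delta$, by a family $\cB_\delta$ of $C\delta$-simple boxes, so that $\sum_\delta \delta^{n/k}\,\#\cB_\delta\leq C$. Bounding each term of this sum separately would only give~($*$).

\subsection{Trees}

Dyadic cubes are closed and contained in~$Q_0$. We write $s(Q)$ for the side of~$Q$ and $|Q|$ for its volume. Two boxes \emph{overlap} if their interiors meet. For a box~$B$ with nonempty interior, let $\avg_B$ denote the mean value over~$B$, and put
\[
\langle B\rangle=\bigl(\avg_B|\nabla^kf|^p\bigr)^{1/p}.
\]

\begin{definition}
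The \emph{level} $\lambda(Q)$ of a dyadic cube~$Q$ is the least number in $\{1,2^k,2^{2k},\dots\}$ that is at least $\langle Q'\rangle$ for all dyadic cubes $Q'\supseteq Q$. The \emph{weight} of~$Q$ is
\[
w(Q)=\lambda(Q)\,s(Q)^k.
\]
\end{definition}

We have $\lambda(Q_0)=w(Q_0)=1$. If $Q'$ is a child of~$Q$, then $\langle Q'\rangle\leq2^{n/p}\langle Q\rangle\leq 2^k\langle Q\rangle$. So there are just two possibilities on passing to a child:
\begin{itemize}
\item
the level stays the same, and the weight is divided by~$2^k$; or
\item
the level is multiplied by~$2^k$, and the weight stays the same.
\end{itemize}
The levels are bounded, because $f$ is smooth. It follows that for each $\delta\in\Delta$ the maximal cubes of weight~$\delta$ form a finite tiling $\cP_\delta$ of~$Q_0$.

A \emph{root} is either $Q_0$ or a cube whose level exceeds that of its parent. The \emph{tree} of a root~$T$ consists of the dyadic cubes $Q\subseteq T$ with $\lambda(Q)=\lambda(T)$. Each dyadic cube belongs to exactly one tree, and each cube~$Q$ that is not a root belongs to $\cP_{w(Q)}$. The maximal dyadic subcubes of~$T$ that are not in its tree are called the \emph{exits} of the tree. They do not overlap one another, and they have level $2^k\lambda(T)$.

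\begin{lemma}
\label{lem:roots}
Summing over all roots, we have $\sum_T\lambda(T)^{n/k}\,|T|\leq C$.
\end{lemma}

\begin{proof}
The only root of level~$1$ is~$Q_0$. The roots of a given level $\lambda>1$ do not overlap, and each satisfies $\langle T\rangle>2^{-k}\lambda$. Their total volume is therefore at most $2^{kp}\lambda^{-p}$. The series $\sum_\lambda\lambda^{n/k-p}$ is geometric, and it converges because $p>n/k$.
\end{proof}

We need two standard facts about polynomials. First, let $B$ be a dyadic cube of side~$s$, or the union of two such cubes with a common horizontal facet. By the Poincar\'e and Sobolev inequalities, rescaled, there is a polynomial~$P_B$ with
\begin{equation}
\label{eq:approx}
\max_B|f-P_B|\leq Cs^k\langle B\rangle,
\qquad
\avg_B|\partial_n(f-P_B)|\leq Cs^{k-1}\langle B\rangle.
\end{equation}
We fix a choice of $P_B$ for each such~$B$. Second, all norms on a finite-dimensional space are equivalent. So every polynomial~$P$ on a cube~$Q$ of side~$s$ and dimension at most~$n$ satisfies
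\begin{equation}
\label{eq:markov}
\max_Q|\nabla P|\leq Cs^{-1}\max_Q|P|,
\qquad
\max_Q|P|\leq C\avg_Q|P|.
\end{equation}

By~\eqref{eq:approx}, each dyadic cube~$Q$ is $Cw(Q)$-simple. Thus $\cP_\delta$ is already a cover by $C\delta$-simple boxes. It is too large, and we now merge its cubes vertically.

\subsection{Runs}

Until the end of Section~\ref{subsec:one}, fix a root~$T$, with tree~$\cT$ and level~$\lambda$.

A cube $Q\in\cT$ is \emph{inner} if the concentric cube of three times the side is a union of cubes of~$\cT$ of side~$s(Q)$. Otherwise $Q$ is \emph{outer}. Note that $T$ is outer. Hence an inner cube~$Q$, together with all its neighbours of the same size, belongs to~$\cP_{w(Q)}$.

\begin{lemma}
\label{lem:outer}
The outer cubes of~$\cT$ satisfy $\sum_Q|Q|\leq C|T|$.
\end{lemma}

\begin{proof}
An outer cube~$Q$ either meets the boundary of~$T$, or has a neighbour of the same size that lies in an exit. In both cases $Q$ meets the boundary of a cube~$R$ with $s(R)\geq s(Q)$, where $R$ is $T$ or an exit. At most $C(s(R)/s)^{n-1}$ dyadic cubes of side $s\leq s(R)$ meet the boundary of~$R$, and their total volume is at most $Cs\cdot s(R)^{n-1}$. Summing over dyadic $s \leq s(R)$ gives $C|R|$. Finally, the exits have total volume at most~$|T|$.
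\end{proof}

A \emph{stack} is a box formed by one or more inner cubes of~$\cT$ of the same size, placed directly on top of one another. Its \emph{width} $s(S)$ and its \emph{weight} $w(S)$ are the side and the weight of those cubes. A \emph{run} is a stack that cannot be extended by a further inner cube of the same size. Immediately below each run lies an outer cube of that size, so Lemma~\ref{lem:outer} gives
\begin{equation}
\label{eq:runs}
\sum_{\text{runs }S}s(S)^n\leq C|T|.
\end{equation}

The next proposition is the heart of the paper.

\begin{proposition}
\label{prop:stacks}
The runs of~$\cT$ can be cut into stacks so that each resulting stack~$S$ is $Cw(S)$-simple, and so that these stacks satisfy
\[
\sum_Ss(S)^n\leq C|T|.
\]
\end{proposition}

Every slice of a stack is a slice of one of its cubes, so the condition on slices holds automatically. We must arrange that each stack is either a single cube or a box on which $f$ is $Cw(S)$-monotone. The argument for $k\geq2$ is in Section~\ref{subsec:two}, and the argument for $k=1$ is in Section~\ref{subsec:one}.

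\subsection{Two or more derivatives}
\label{subsec:two}

Suppose that $k\geq2$. For a dyadic cube~$Q$, let $h_Q=\partial_nP_Q$. For $Q\in\cT$, define
\[
\eta(Q)=\frac{w(Q)}{s(Q)}=\lambda\,s(Q)^{k-1},
\qquad
v(Q)=\frac{\avg_Q|\partial_nf|}{\eta(Q)}.
\]
We think of $\eta(Q)$ as the natural unit of slope on~$Q$.

\begin{lemma}
\label{lem:compare}
There is a constant $A=A(n,k,p)$ such that the following hold for all $Q\in\cT$.
\begin{itemize}
\item[(1)]
$|f-P_Q|\leq Aw(Q)$ on~$Q$.
\item[(2)]
If $R\subseteq Q$ belongs to~$\cT$ or is an exit, then $|h_R-h_Q|\leq A\eta(Q)$ on~$R$, and $\avg_R|\partial_nf-h_R|\leq A\eta(Q)$.
\item[(3)]
If $Q'\in\cT$ shares a horizontal facet with~$Q$, then $|h_Q-h_{Q'}|\leq A\eta(Q)$ on that facet.
\item[(4)]
If $v(Q)<1$, then $|h_Q|\leq A\eta(Q)$ on~$Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Item~(1) and the second half of~(2) follow from~\eqref{eq:approx}.

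If $R''$ is a child of a cube $R'\in\cT$, then~\eqref{eq:approx} gives $|P_{R''}-P_{R'}|\leq Cw(R')$ on~$R''$. By~\eqref{eq:markov}, we have $|h_{R''}-h_{R'}|\leq C\eta(R')$ there. Add these bounds along the chain of cubes from $Q$ to~$R$. Since $k\geq2$, the numbers $\eta(R')$ decrease geometrically. This gives the first half of~(2).

For~(3), note that $\langle Q\cup Q'\rangle\leq\lambda$. Compare each of $P_Q$ and $P_{Q'}$ with $P_{Q\cup Q'}$, again by \eqref{eq:approx} and~\eqref{eq:markov}.

For~(4), the hypothesis and~\eqref{eq:approx} give $\avg_Q|h_Q|\leq C\eta(Q)$, and we apply~\eqref{eq:markov}.
\end{proof}

We sort the cubes of~$\cT$ into three classes.
\begin{itemize}
\item
$Q$ is \emph{flat} if $\max_Q|h_Q|\leq8A\eta(Q)$.
\item
$Q$ is \emph{steep} if it is not flat and $\min_Q|h_Q|\geq3A\eta(Q)$.
\item
$Q$ is \emph{mixed} if it is neither flat nor steep.
\end{itemize}
Steep cubes will merge at no cost. The next two lemmas pay for the other classes.

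\begin{lemma}
\label{lem:mixed}
The mixed cubes satisfy $\sum_Q|Q|\leq C|T|$.
\end{lemma}

\begin{proof}
Let $Q$ be mixed. By~\eqref{eq:markov}, there is an integer $a=a(n,k)\geq1$ such that $|h_Q|$ is at least half its maximum on some dyadic subcube $Q^*\subset Q$ of side $2^{-a}s(Q)$. Thus $|h_Q|>4A\eta(Q)$ on~$Q^*$. If $R\in\cT$ lies in~$Q^*$, then Lemma~\ref{lem:compare}(2) gives
\[
|h_R|>3A\eta(Q)\geq3A\eta(R)\qquad\text{on $R$.}
\]
So $Q^*$ contains no mixed cube.

Suppose that $Q_1,Q_2$ are mixed and that $Q_1^*,Q_2^*$ overlap. Then $s(Q_2)>2^{-a}s(Q_1)$, since otherwise $Q_2$ would lie in~$Q_1^*$. Hence almost every point of~$T$ lies in at most $a$ of the cubes~$Q^*$, and
\[
\sum_Q|Q|=2^{an}\sum_Q|Q^*|\leq a\,2^{an}|T|.\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem:flat}
The flat cubes satisfy $\sum_Qv(Q)|Q|\leq C|T|$.
\end{lemma}

\begin{proof}
Define a function $u$ almost everywhere on~$T$ as follows. On each exit~$R$ it is the constant $\avg_R|\partial_nf|$, and elsewhere it is $|\partial_nf|$. Then $\int_Qu=\int_Q|\partial_nf|$ for every $Q\in\cT$.

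Let $Q$ be flat. If $R\subseteq Q$ belongs to~$\cT$ or is an exit, then Lemma~\ref{lem:compare}(2) gives $\avg_R|\partial_nf|\leq10A\eta(Q)$. A point of~$Q$ outside the exits lies in arbitrarily small such cubes, and $\partial_nf$ is continuous. Therefore $u\leq10A\eta(Q)$ almost everywhere on~$Q$. Now
\[
\sum_{Q\text{ flat}}v(Q)|Q|
=\int_T\ \sum_{\substack{Q\text{ flat}\\ z\in Q}}\frac{u(z)}{\eta(Q)}\ dz.
\]
For almost every~$z$, the terms of the inner sum are at most $10A$. Unless they all vanish, they are distinct members of a geometric progression with ratio $2^{k-1}\geq2$. So the inner sum is at most $20A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stacks} for $k\geq2$]
Call a cube \emph{light} if $v(Q)<1$. Light cubes are flat, by Lemma~\ref{lem:compare}(4). Consider a run of width~$s$ and weight~$\delta$. Remove from it the mixed cubes, and also the flat cubes that are not light. Each removed cube becomes a stack by itself.

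What remains is a collection of maximal stacks made of steep and light cubes. By parts (3) and~(4) of Lemma~\ref{lem:compare}, a steep cube is never directly above or below a light cube. By part~(3), the polynomials $h_Q$ on two consecutive steep cubes have the same sign. So there are two kinds of remaining stack.

\emph{Stacks of steep cubes.}
Suppose that the common sign is positive; the other case is symmetric. On each cube~$Q$ of the stack, $P_Q$ increases along vertical lines, and it gains at least $3A\delta$ from bottom to top. By Lemma~\ref{lem:compare}(1), the function $f$ is $2A\delta$-increasing on~$Q$. Moreover, on every vertical line its value at the top of~$Q$ is larger than its value at the bottom. Errors therefore do not accumulate from cube to cube, and $f$ is $4A\delta$-increasing on the whole stack. We leave such a stack uncut.

\emph{Stacks of light cubes.}
Proceed upwards, making a cut whenever the sum of $v(Q)$ since the previous cut reaches~$1$. Each piece has $\sum v(Q)\leq2$, and every piece except the last has $\sum v(Q)\geq1$. Let $S=D\times I$ be one of the pieces. For $t,t'\in I$,
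\[
\avg_{x\in D}|f(x,t')-f(x,t)|\leq s^{1-n}\int_S|\partial_nf|=\delta\sum_{Q}v(Q)\leq2\delta,
\]
where the sum is over the cubes that form~$S$. The function $x\mapsto f(x,t')-f(x,t)$ is within $2A\delta$ of a polynomial on~$D$. By~\eqref{eq:markov}, it is bounded by $C\delta$ at every point of~$D$. So $f$ is $C\delta$-monotone on~$S$.

A flat cube that is not light has $v(Q)\geq1$. The number of stacks into which we have cut the run is therefore at most
\[
C\Bigl(1+\#\{\text{mixed cubes of the run}\}+\sum_{\text{flat cubes $Q$ of the run}}v(Q)\Bigr).
\]
Multiply by $s^n$ and sum over all runs of all widths. The three resulting sums are bounded by \eqref{eq:runs}, Lemma~\ref{lem:mixed} and Lemma~\ref{lem:flat}.
\end{proof}

\subsection{One derivative}
\label{subsec:one}

When $k=1$ there is no geometric progression to exploit. On the other hand, the polynomials $P_Q$ are now constants, so a single vertical line tells us how $f$ behaves on a whole run. We need a lemma in one variable. The quantity $E$ in its proof is a variant of the truncated variation~\cite{Lochowski}.

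\begin{lemma}
\label{lem:line}
Let $u$ be a continuous function on a compact interval, with finite total variation $\Var(u)$. For each $\eps>0$, the interval can be cut into $m(\eps)$ pieces on which $u$ is $\eps$-monotone, in such a way that for every $\eps_0>0$ we have
\[
\sum_{\eps=\eps_0,\,\eps_0/2,\,\eps_0/4,\,\dots}\eps\,m(\eps)\leq2\Var(u)+2\eps_0.
\]
\end{lemma}

\begin{proof}
Let $E(\eps)$ be the maximum of
\[
\sum_{i=1}^m|u(t_i)-u(t_{i-1})|-\eps m
\]
over all $m\geq1$ and all sequences $t_0\leq\dots\leq t_m$ from one endpoint of the interval to the other. Only boundedly many values of~$m$ can compete, so the maximum exists by compactness. Choose a maximizing sequence, and let $m(\eps)$ be its number of pieces.

Consider a piece on which $u(t_{i-1})\leq u(t_i)$. Suppose it contained points $t<t'$ with $u(t)>u(t')+\eps$. Inserting these points would raise the sum of absolute differences by more than~$2\eps$, and the penalty by exactly~$2\eps$. This contradicts maximality, so $u$ is $\eps$-increasing on the piece. The other pieces are treated symmetrically.

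Using the same sequence at the parameter $\eps/2$ gives
\[
E(\eps/2)-E(\eps)\geq\tfrac12\,\eps\,m(\eps).
\]
These differences telescope, and $-\eps_0\leq E(\eps)\leq\Var(u)$ for all $\eps\leq\eps_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stacks} for $k=1$]
Write $T=D_T\times I_T$. For $x\in D_T$, apply Lemma~\ref{lem:line} to the function $f(x,\cdot)$ on~$I_T$, and call the resulting numbers $m(x,\eps)$.

Let $s\leq s(T)$ be a dyadic length, and let $D\subseteq D_T$ be a dyadic $(n-1)$-cube of side~$s$. (If $n=1$, then $D$ is a point, of measure~$1$.) The runs of width~$s$ over~$D$ have weight $\delta=\lambda s$. Choose $x_D\in D$ to minimize $m(x,\delta)$, and let $m_s(D)$ be this minimum. Mark the heights at which Lemma~\ref{lem:line} cuts the line over~$x_D$.

From the runs of width~$s$ over~$D$, remove the cubes that meet a marked height. Each becomes a stack by itself. On every remaining maximal stack, $f(x_D,\cdot)$ is $\delta$-monotone. Also $|f(x,t)-f(x_D,t)|\leq C\delta$ throughout the stack, by~\eqref{eq:approx}. So $f$ is $C\delta$-monotone on it.

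The number of stacks of width~$s$ over~$D$ exceeds the number of runs by at most $Cm_s(D)$. In view of~\eqref{eq:runs}, it remains to bound $\sum_s\sum_Ds^nm_s(D)$. For almost every $x\in D_T$ and each~$s$, there is a unique cube $D_s(x)$ containing~$x$, and $m_s(D_s(x))\leq m(x,\lambda s)$. Lemma~\ref{lem:line}, with $\eps_0=\lambda s(T)$, now gives
\[
\sum_s\sum_Ds^nm_s(D)
=\int_{D_T}\sum_ss\,m_s(D_s(x))\,dx
\leq\frac2\lambda\int_T|\partial_nf|+2|T|.
\]
The right-hand side is at most $4|T|$, because $\avg_T|\partial_nf|\leq\langle T\rangle\leq\lambda$.
\end{proof}

\subsection{The covers}

Apply Proposition~\ref{prop:stacks} to every tree. For $\delta\in\Delta$, let $\cB_\delta$ consist of the outer cubes that belong to~$\cP_\delta$, together with the resulting stacks of weight~$\delta$. This is a finite tiling of~$Q_0$ by $C\delta$-simple boxes. The width of an outer cube means its side.

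\begin{proposition}
\label{prop:covers}
The tilings $\cB_\delta$ have the following properties.
\begin{itemize}
\item[(1)]
$\sum_{\delta\in\Delta}\delta^{n/k}\,\#\cB_\delta\leq C$.
\item[(2)]
No point lies in more than $2^n$ boxes of~$\cB_\delta$.
\item[(3)]
At most $C\,\#\cB_\delta$ subfamilies of~$\cB_\delta$ have nonempty intersection.
\end{itemize}
\end{proposition}

\begin{proof}
A box of $\cB_\delta$ that has width~$s$ and comes from the root~$T$ satisfies $\delta^{n/k}=\lambda(T)^{n/k}s^n$. By Lemma~\ref{lem:outer} and Proposition~\ref{prop:stacks}, the boxes coming from~$T$ contribute at most $C\lambda(T)^{n/k}|T|$ to the sum in~(1). Now apply Lemma~\ref{lem:roots}.

Each box containing a given point fills at least one of the $2^n$ orthants near that point. The boxes do not overlap, so this proves~(2).

For~(3), consider a subfamily whose intersection is nonempty. The intersection is a box; let $z$ be its corner with the smallest coordinates. We claim that $z$ is a vertex of some member of the subfamily.

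Suppose that all the members have the same width. Their horizontal projections are then dyadic cubes of equal size, which intersect in a common face. So $z$ is a vertex of the member whose bottom is highest.

Suppose instead that the widths differ. A stack touches only boxes of its own width, because its cubes are inner. So a narrowest member is a single cube~$Q$. The vertices of all the members have coordinates that are multiples of~$s(Q)$. Hence the intersection is a face of~$Q$, and $z$ is a vertex of~$Q$.

This proves the claim. There are at most $2^n\,\#\cB_\delta$ vertices, and by~(2) each of them lies in the intersection of at most $2^{2^n}$ subfamilies.
\end{proof}

\begin{corollary}
\label{cor:cube}
For every face $\Phi$ of~$Q_0$, including $Q_0$ itself,
\[
\sum_{\delta\in\Delta}\delta^{n/k}\,N_{C\delta}(f|_\Phi)\leq C.
\]
\end{corollary}

\begin{proof}
Cover $\Phi$ by the boxes $B\cap\Phi$ with $B\in\cB_\delta$. All nonempty intersections of these boxes are $C\delta$-simple. Proposition~\ref{prop:gluing}, Corollary~\ref{cor:simple}, and parts (2) and~(3) of Proposition~\ref{prop:covers} give $N_{C\delta}(f|_\Phi)\leq C\,\#\cB_\delta$. Now use part~(1).
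\end{proof}


\section{Total persistence}
\label{sec:total}

\subsection{The main inequality}

From here on, constants may also depend on~$M$.

\begin{theorem}
\label{thm:main}
Suppose that $kp>n$. Then every $f\in W^{k,p}(M)$ satisfies
\[
\Pers_{n/k}(f)\leq C\norm{f}_{W^{k,p}}^{n/k}.
\]
\end{theorem}

\begin{proof}
The space $W^{k,\infty}(M)$ embeds in $W^{k,p}(M)$ for every finite~$p$, so we may suppose that $p<\infty$. By homogeneity we may also suppose that $\norm{f}_{W^{k,p}}\leq1$.

Fix a smooth triangulation of~$M$. For an $n$-simplex with barycentric coordinates $\beta_0,\dots,\beta_n$, the region where $\beta_0$ is largest is diffeomorphic to~$Q_0$, by the coordinates $\beta_i/\beta_0$. Taking each vertex of each $n$-simplex in turn, we cover $M$ by finitely many smoothly embedded cubes. They are subpolyhedra, and any nonempty intersection of them is a face of each.

First let $f$ be smooth. Its pullback to each cube has norm at most~$C$. We apply Corollary~\ref{cor:cube} to a fixed multiple of each pullback, and then apply Proposition~\ref{prop:gluing} to the cover by cubes. This gives a constant $C_1$ with
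\begin{equation}
\label{eq:global}
\sum_{\delta\in\Delta}\delta^{n/k}\,N_{C_1\delta}(f)\leq C_1.
\end{equation}

For general~$f$, choose smooth functions $f_\nu$ in the unit ball of $W^{k,p}(M)$ that converge to~$f$ in norm, and hence uniformly. For each fixed~$\delta$, Lemma~\ref{lem:stability} gives $N_{2C_1\delta}(f)\leq N_{C_1\delta}(f_\nu)$ once $\nu$ is large. Applying this to finite partial sums of~\eqref{eq:global}, we find that
\[
\sum_{\delta\in\Delta}\delta^{n/k}\,N_{2C_1\delta}(f)\leq C_1.
\]

Finally, let $J$ be a finite bar, and let $\delta$ be the largest element of~$\Delta$ with $2C_1\delta<|J|$. Then $|J|\leq C\delta$. This follows from maximality when $\delta<1$, and from $|J|\leq2\max|f|\leq C$ when $\delta=1$. The bar~$J$ contributes $\delta^{n/k}$ to the corresponding term of the last sum. The theorem follows.
\end{proof}

\subsection{Sharpness}

\begin{theorem}
\label{thm:lengths}
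Suppose that $kp>n$. A finite or countable family $(\ell_i)$ of positive numbers is the family of lengths of the finite bars of some $f\in W^{k,p}(M)$ if and only if $\sum_i\ell_i^{n/k}<\infty$.
\end{theorem}

\begin{proof}
Necessity is Theorem~\ref{thm:main}. For sufficiency, add to the family one further number that is at least as large as all the others. Put $r_i=c\,\ell_i^{1/k}$, so that $\sum_ir_i^n$ tends to zero with~$c$. Dyadic cubes of total volume at most~$1$ can be packed into the unit cube, in decreasing order of size. So, for small~$c$, a coordinate cube in~$M$ contains disjoint closed balls $B(z_i,r_i)$.

Let $\phi$ be a smooth radial function with $\phi(0)=1$, which decreases strictly with the radius inside the unit ball and vanishes outside it. Define
\[
f(z)=-\sum_i\ell_i\,\phi\Bigl(\frac{z-z_i}{r_i}\Bigr).
\]
The partial sums converge uniformly and are bounded in $W^{k,\infty}(M)$, so $f\in W^{k,\infty}(M)$. A sublevel set at $t<0$ is a finite disjoint union of balls or points, one for each $i$ with $\ell_i\geq-t$. A sublevel set at $t\geq0$ is all of~$M$. The finite bars are therefore the intervals $[-\ell_i,0)$, with one longest interval omitted.
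\end{proof}

\begin{remark*}
The inequality of Theorem~\ref{thm:main} fails if $kp<n$, and also if $kp=n$ and $p>1$. In these cases every ball supports smooth functions with maximum~$1$ and arbitrarily small $W^{k,p}$ norm. Take two of them, supported in disjoint balls in one component of~$M$. The negative of their sum has a finite bar of length at least~$1$. So the only pair $(k,p)$ that we leave undecided is $(n,1)$.
\end{remark*}

\subsection{Consequences}

We begin with the exponent omitted in~\cite{CEHM}.

\begin{corollary}
\label{cor:lipschitz}
Every Lipschitz function $f:M\to\R$ satisfies $\Pers_n(f)\leq C\Lip(f)^n$.
\end{corollary}

\begin{proof}
Subtracting a constant on each component of~$M$ does not change the lengths of the bars. We may therefore assume that $\norm{f}_{W^{1,\infty}}\leq C\Lip(f)$, and apply Theorem~\ref{thm:main}.
\end{proof}

It is classical that the $n$-th powers of the edge lengths of a minimal spanning tree in the unit $n$-cube have a bounded sum~\cite{Steele}. This is the degree-zero part of the next statement. Sums of this kind in higher degrees were studied by Schweinhart~\cite{Schweinhart}.

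\begin{corollary}
For every finite set $X\subset[0,1]^n$, the finite bars of the \v{C}ech filtration of~$X$, in all degrees, satisfy $\sum_J|J|^n\leq C$. The constant depends only on~$n$.
\end{corollary}

\begin{proof}
By the nerve theorem, the barcode is that of the sublevel sets of the distance function to~$X$ on~$\R^n$. Moving a point straight towards its nearest point in the cube does not increase its distance to any point of~$X$. So we get the same barcode by restricting the distance function to the cube. It is $1$-Lipschitz, and Corollary~\ref{cor:lipschitz} applies.
\end{proof}

When $k=n$, Theorem~\ref{thm:main} bounds the total length of the finite bars by $C\norm{f}_{W^{n,p}}$, for any $p>1$. Taking $p=2$ extends the total-length estimate of~\cite{PPS} from surfaces to all dimensions. Here is the corresponding statement about level sets.

\begin{corollary}
\label{cor:levels}
Let $M$ be closed and let $p>1$. Then every $f\in C^n(M)$ satisfies
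\[
\int_\R b\bigl(f^{-1}(t)\bigr)\,dt\leq C\norm{f}_{W^{n,p}}.
\]
\end{corollary}

\begin{proof}
The regular values form an open set, which has full measure by the Morse--Sard theorem. Near a regular value~$t$ the module $H(f)$ is constant, so $b(\{f\leq t\})$ is the number of bars containing~$t$. Therefore
\[
\int_{\min f}^{\max f}b(\{f\leq t\})\,dt\leq\Pers_1(f)+b(M)(\max f-\min f)\leq C\norm{f}_{W^{n,p}}.
\]
The same holds for the sets $\{f\geq t\}$. At a regular value, the Mayer--Vietoris sequence gives
\[
b\bigl(f^{-1}(t)\bigr)\leq b(\{f\leq t\})+b(\{f\geq t\})+b(M).
\]
Integrate this from $\min f$ to $\max f$.
\end{proof}

For $n\geq2$, one derivative fewer is not enough. In the construction of Theorem~\ref{thm:lengths}, take $\ell_i=1/i$ and $r_i=c\,i^{-\alpha}$, with $1/n<\alpha<1/(n-1)$. The resulting function is of class $C^{n-1}$, and the integral in Corollary~\ref{cor:levels} is at least $\sum_i1/i=\infty$.


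\section*{Closing Remarks}

Approximation in the supremum norm is one source of interleavings, and it is the source behind~($*$). The improvement in this paper comes from using a second source, which compares functions on different spaces. Once both are expressed as interleavings, they enter the count of bars in the same way. What remains is a question of analysis: how often, across all scales, can a function stop being nearly monotone?

Several problems are not addressed by our argument. The first is whether the total length of the bars is bounded by the $W^{n,1}$ norm when $n\geq3$. The geometric series in Lemma~\ref{lem:roots} diverges at exactly that point. The second is that~($*$) is proved in~\cite{BPPPSS} also for the pointwise norm of a section of a vector bundle, whereas we have treated only real-valued functions.

Finally, the inverse-image modules of~\cite{BdSS} are defined for maps into any metric space. For a map from a closed $n$-manifold to~$\R^m$, with $m\leq n$, Sard's theorem asks for $n-m+1$ continuous derivatives. Does the same smoothness make the Betti numbers of the fibres integrable? For $m=n$ this follows from the area formula, and for $m=1$ it is Corollary~\ref{cor:levels}.


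\end{document}
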